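\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{The spectral gap of a block shuffle with large blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\maketitle

\begin{abstract}
In a block shuffle of $n$ cards, each subset $A$ of the positions is reshuffled uniformly at a prescribed rate $w_A$. Caputo conjectured that the spectral gap of this chain equals that of a single card. We prove the conjecture for every $n$ and for arbitrary rates, provided that every block contains at least $r$ positions, where $r$ is an absolute constant. The blocks may have different sizes and may intersect in any way. As applications, we find the spectral gap of urn models in which arbitrary groups of large urns are pooled, a sharp inequality for conditional variances of a random permutation, and the gap of the corresponding walks on wreath products.
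\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a homogeneous space of a finite group and consider an invariant Markov chain on $X$. When the permutation representation has multiplicities, the chain acts on each isotypic component through a matrix, and character theory no longer gives its spectrum. Scarabotti and Tolli \cite{ST} showed how a Gelfand--Tsetlin basis diagonalizes these matrices when the chain is adapted to a tower of subgroups. Their model case is a Bernoulli--Laplace diffusion with three urns. For a general arrangement of urns there is no such tower. One can still ask which isotypic component contains the slowest mode, and this is our subject.

We have two examples in mind. In the first, numbered balls are distributed among several urns. At random times a group of urns is selected, their contents are pooled, and the urns are refilled at random. Each group has its own rate. In the second, $n$ cards occupy $n$ positions, and at rate $w_A$ the cards in a set $A$ of positions are rearranged uniformly. This is the \emph{block shuffle} of the weighted hypergraph $(w_A)$, and the first example is one of its quotients. In both examples a single ball or card performs a Markov chain on a much smaller space.

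When every block has two elements, the shuffle has the same spectral gap as one card. This was conjectured by Aldous and proved by Caputo, Liggett and Richthammer \cite{CLR}. Caputo conjectured that the same holds for arbitrary blocks; see \cite{Cesi} and \cite[Conjecture 1.7]{BC}. Bristiel and Caputo \cite{BC} proved it when $w_A$ depends only on $|A|$. Alon, Kozma and Puder \cite{AKP} proved it for blocks that exceed a common subset by at most two points, for certain tree-like hypergraphs, and for blocks of size at least $n-1$. The general conjecture is recorded as open in \cite{CQS,LP}. For the related energy exchange models, one particle does not always determine the gap, but two do \cite{CQS}.

We prove Caputo's conjecture for all weighted hypergraphs whose blocks have at least $r$ points, where $r$ depends neither on $n$ nor on the rates (Theorem \ref{main}). Thus the condition $|A|\ge n-1$ of \cite{AKP} becomes $|A|\ge r$. We do not compute $r$, and we do not settle the conjecture for hypergraphs with smaller blocks.

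There are four further sections. Section 2 contains the statement and two general tools. We use neither the octopus inequality of \cite{CLR} nor induction on $n$. Instead, we maximize an eigenvector over product vectors, and we turn the maximizer into a test function for one card. In Section 3 this settles all Young diagrams with at least three boxes outside the first row. Product vectors and the averaging of their factors also occur in the study of synchronous updates in \cite{BC} and of the hidden model in \cite{CQS}.

Section 4 treats the two remaining constituents of the module $M^{n-2,1,1}$. The representation $S^{n-2,2}$ is the hard case, because the preceding method leaves no margin for it. There we perturb the eigenvector by a diagonal matrix, obtained from a fixed point theorem, before maximizing. Section 5 gives the applications.

\medskip
\noindent{\bf Notation.} We set $I(n)=\{1,\dots,n\}$ and denote by $e_1,\dots,e_n$ the standard basis of $\CC^n$. For a partition $\mu$ of $n$, $S^\mu$ is the corresponding irreducible representation of $S_n$, and $n-\mu_1$ is its \emph{depth}. We refer to \cite{FH} for the representation theory. We identify $S^{n-1,1}$ with the space $V$ of vectors with sum zero, and $\Pi$ is the orthogonal projection onto $V$.

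For $A\subseteq I(n)$ we always write $a=|A|$. The mean of a vector $u$ on $A$ is $\bar u_A$. The projection $P_A$ replaces $u$ by $\bar u_A$ on $A$ and leaves it unchanged elsewhere, and $Q_A=1-P_A$. The operators $\Pi,P_A,Q_A$ also act on functions $p$ from $I(n)$ to a Hilbert space, normed by $\|p\|^2=\sum_x\|p_x\|^2$. We have
\begin{equation}\label{pairs}
\|Q_Ap\|^2=\frac1{2a}\sum_{x,y\in A}\|p_x-p_y\|^2 .
\end{equation}
We put
\[
\pi_A=\frac1a\Pi\one_A,\qquad \delta_A=\|\pi_A\|^2=\frac1a-\frac1n ,
\]
so that $\Pi e_z=Q_Ae_z+\pi_A$ for $z\in A$. When $A$ is fixed we drop it from the notation. For a matrix $T$ we write $T[y]=\langle Ty,y\rangle$; its operator and Hilbert--Schmidt norms are $\|T\|$ and $\|T\|_\HS$. The \emph{projective norm} of a tensor is the infimum of $\sum_j\prod_i\|y_{ij}\|$ over its expressions $\sum_j\bigotimes_iy_{ij}$. The letters $C,c$ stand for positive absolute constants, which may change from line to line.

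\section{General theory}

\subsection{Block shuffles}

\begin{definition}{\rm
Let $w_A\ge0$ be given for the subsets $A$ of $I(n)$. The sets with $w_A>0$ are the \emph{blocks}. If $S_A$ is the group of permutations supported in $A$, we set
\[
\cP_A=\frac1{a!}\sum_{g\in S_A}g,\qquad \Delta=\sum_Aw_A(1-\cP_A).
\]
We denote by $\lambda_\mu$ the least eigenvalue of $\Delta$ on $S^\mu$, and we put $\gamma=\lambda_{(n-1,1)}$.}
\end{definition}

The spectral gap of the shuffle is $\min_{\mu\ne(n)}\lambda_\mu$. That of one card is $\gamma$.

\begin{theorem}\label{main}
There is an absolute constant $r$ with the following property. If every block has at least $r$ points, then $\lambda_\mu\ge\gamma$ for every partition $\mu\ne(n)$. In other words, the block shuffle has the same spectral gap as the random walk on $I(n)$ that jumps from $x$ to $y$ at rate $\sum_{A\ni x,y}w_A/|A|$.
\end{theorem}

The proof is completed at the end of Section 4. The block $I(n)$ adds the same constant to all the $\lambda_\mu$ with $\mu\neq(n)$, so we assume $w_{I(n)}=0$. Since $\Delta\ge0$, we may also assume $\gamma>0$. Then $n>r$, every point lies in a block, and every block satisfies $n^{-2}\le\delta_A\le1/r$. By the definition of $\gamma$, applied to each coordinate,
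\begin{equation}\label{poincare}
\sum_Aw_A\|Q_Ap\|^2\ge\gamma\|\Pi p\|^2
\end{equation}
for every function $p$ with values in a Hilbert space.

\subsection{A criterion for the inequality $\lambda_\mu\ge\gamma$}

For $\eta,\delta\in[0,1]$ define
\[
B(\eta,\delta)=\eta-\tfrac14\eta(1-\eta)+\tfrac1{32}\delta(1-\eta).
\]
Note that
\begin{equation}\label{Blower}
B(\eta,\delta)\ge\eta^2\qquad\text{and}\qquad B(\eta,\delta)\ge(\eta+\delta)/32 .
\end{equation}

\begin{proposition}\label{criterion}
Let $\Delta f=\lambda f$ in a representation of $S_n$, and let $\ell$ be a linear functional with $\ell(f)=1$. Let $p$ take values in a Hilbert space, with $\sum_xp_x=0$ and $\|p\|=1$, and put $\eta_A=\|P_Ap\|^2$. If
\[
|\ell(\cP_Af)|\le B(\eta_A,\delta_A)
\]
for every block $A$, then $\lambda\ge\gamma$.
\end{proposition}

\begin{proof}
Put $h_x=\|p_x\|$ and $t=\|\Pi h\|^2\le1$. We claim that, for every block,
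\begin{equation}\label{modulus}
\|Qh\|^2-t(1-\eta)\le(1-\eta)(4\eta-\delta/2).
\end{equation}
By \eqref{pairs}, $\|Qh\|^2\le\|Qp\|^2=1-\eta$, which proves the claim if $\eta\ge1/2$. In general, $\sum_{x\in A}h_x\ge\sqrt{1-\eta}$ and $\sum_{x\notin A}h_x\le\sqrt{(n-a)\eta}$. Therefore
\[
\|\Pi Ph\|\ge\frac{\langle h,\pi\rangle}{\sqrt\delta}
=\sqrt\delta\sum_{x\in A}h_x-\frac1{n\sqrt\delta}\sum_{x\notin A}h_x
\ge\sqrt{\delta(1-\eta)}-\sqrt\eta ,
\]
and so $\|\Pi Ph\|^2\ge\frac12\delta(1-\eta)-\eta$. The left side of \eqref{modulus} equals $t\eta-\|\Pi Ph\|^2$, which is then at most $2\eta-\frac12\delta(1-\eta)$. This proves the claim for $\eta\le1/2$.

Now add \eqref{poincare} for $p$ and for $h$, with coefficients $1-t/16$ and $1/16$. By \eqref{modulus},
\[
\gamma\le\sum_Aw_A\bigl(1-B(\eta_A,\delta_A)\bigr)
\le\operatorname{Re}\sum_Aw_A\bigl(1-\ell(\cP_Af)\bigr)=\lambda .\qedhere
\]
\end{proof}

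\subsection{Averages of multilinear forms}

Let $W$ be a finite dimensional Hilbert space. We call a $k$-linear form $T$ on $W^n$ \emph{harmonic} if it vanishes whenever one of its arguments is a constant function, and if
\[
T(u_1,\dots,u_k)=\sum_{x_1,\dots,x_k\ \mathrm{distinct}}
T_{x_1,\dots,x_k}\bigl(u_1(x_1),\dots,u_k(x_k)\bigr)
\]
for some $k$-linear forms $T_{x_1,\dots,x_k}$ on $W$. Its norm $\|T\|$ is the maximum of $|T|$ on $k$-tuples of unit vectors.

\begin{lemma}\label{averaging}
If $T$ is harmonic and $g$ is uniformly distributed in $S_A$, then
\[
|\mathbb E\,T(gu_1,\dots,gu_k)|\le\|T\|
\sum_{\substack{J\subseteq I(k)\\|J|\ne1}}(k\sqrt\delta)^{|J|}
\prod_{i\in J}\|Qu_i\|\prod_{i\notin J}\|\Pi Pu_i\| .
\]
\end{lemma}

\begin{proof}
Put $v_i=Qu_i$, so that $gu_i=Pu_i+gv_i$, and expand. Consider the term in which $gv_i$ is chosen exactly for $i\in J$, and let $j=|J|\ge1$. It vanishes if $j>a$. Otherwise, for distinct points $x_i$, the tensor $\mathbb E\bigotimes_{i\in J}(gv_i)(x_i)$ is zero unless all the $x_i$ lie in $A$. In that case it equals
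\[
\frac{(a-j)!}{a!}\sum_{\substack{y_i\in A\\ \mathrm{distinct}}}\ \bigotimes_{i\in J}v_i(y_i)
=\frac{(a-j)!}{a!}\sum_{\sigma\in S_J}\operatorname{sgn}(\sigma)
\bigotimes_{O}\ \sum_{y\in A}\bigotimes_{i\in O}v_i(y),
\]
where $O$ runs over the cycles of $\sigma$. Here we used that the determinant of the matrix $(\one_{\{y_i=y_l\}})_{i,l\in J}$ is $1$ if the $y_i$ are distinct and $0$ otherwise.

A cycle of length one contributes zero. By the Cauchy--Schwarz inequality, a longer cycle contributes a tensor of projective norm at most $\prod_{i\in O}\|v_i\|$. Hence the displayed tensor is zero for $j=1$, and in general its projective norm is at most
\[
\binom aj^{-1}\prod_{i\in J}\|v_i\|\le(k/a)^j\prod_{i\in J}\|v_i\|.
\]
Each elementary summand $\bigotimes_{i\in J}\xi_i$ of it gives a value of $T$ with arguments $\xi_i\one_A$ for $i\in J$ and $Pu_i$ for $i\notin J$. We may apply $\Pi$ to every argument, and $\|\Pi\one_A\|=a\sqrt\delta$. The bound follows.
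\end{proof}

\section{Representations of depth at least three}

\subsection{Bounded depth}

\begin{proposition}\label{bounded}
For each $k\ge3$ there is $r_k$ such that $\lambda_\mu\ge\gamma$ whenever $\mu$ has depth $k$ and all blocks have at least $r\ge r_k$ points.
\end{proposition}

\begin{proof}
By Young's rule, $S^\mu$ occurs in the module $M^{n-k,1^k}$ of functions on $k$-tuples of distinct points, and it does not occur in $M^{n-k+1,1^{k-1}}$. So an eigenvector $f$ for $\lambda_\mu$ may be realized as a function on such $k$-tuples whose sum in each variable is zero. We regard $f$ as a harmonic form with $W=\CC$.

Scale $f$ so that $\|f\|=f(u_1,\dots,u_k)=1$ for some unit vectors $u_i\in V$. Let $\ell$ be evaluation at $(u_1,\dots,u_k)$ and let $p_x=k^{-1/2}(u_1(x),\dots,u_k(x))$. For a block $A$, the number $\eta$ is the mean of the $\|Pu_i\|^2$. In Lemma \ref{averaging}, the term $J=\emptyset$ is thus at most
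\[
\eta^{k/2}\le\eta^{3/2}\le\eta-\tfrac12\eta(1-\eta).
\]
Since $\|Qu_i\|^2\le k(1-\eta)$ and $\|Pu_i\|^2\le k\eta$, the other terms add up to at most
\[
C_k(1-\eta)(\delta\sqrt\eta+\delta^{3/2})\le2C_kr^{-1/2}(1-\eta)(\eta+\delta),
\]
where $C_k$ depends only on $k$. If $2C_kr^{-1/2}\le1/32$, Proposition \ref{criterion} applies.
\end{proof}

\subsection{Symmetrization of product vectors}

A nonzero complex symmetric form of degree at least three attains its norm only at collinear vectors \cite{HKW,CR}. We need a quantitative version that does not depend on the dimension.

\begin{lemma}\label{symmetrization}
There is an absolute constant $c_1>0$ with the following property. Let $\psi_1,\dots,\psi_n$ be unit vectors of a complex Hilbert space, and let $\rho_x=\psi_x\psi_x^*$, with the Hilbert--Schmidt norm. If $a\ge3$, the projective norm of $\cP_A(\psi_1\otimes\dots\otimes\psi_n)$ is at most $\exp(-c_1\|Q_A\rho\|^2)$.
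\end{lemma}

\begin{proof}
Let $T$ be a symmetric trilinear form of norm at most one. We first show that, for some absolute $c_0>0$,
\begin{equation}\label{strict}
|T(\phi,\phi,z)+T(\omega,\omega,z)|\le2-c_0
\end{equation}
whenever $\phi,\omega$ are orthonormal and $\|z\|=1$. We may work in $\CC^3$. By compactness it suffices to exclude $T(\phi,\phi,z)=T(\omega,\omega,z)=1$.

In that case $T(\phi,\phi,\cdot)=T(\omega,\omega,\cdot)=\langle\cdot,z\rangle$. Putting $(\phi\pm\omega)/\sqrt2$ in the first two arguments, we see that both functionals $\langle\cdot,z\rangle\pm T(\phi,\omega,\cdot)$ have norm at most one. Hence $T(\phi,\omega,\cdot)=0$, and $\langle\phi,z\rangle=T(\omega,\omega,\phi)=0$. The polynomial $T(\phi+tz,\phi+tz,\phi+tz)$ is then bounded by $2\sqrt2$ on $|t|=1$, while its linear coefficient is $3$. This contradicts Cauchy's estimate and proves \eqref{strict}.

Up to a phase, two unit vectors may be written as $\psi_x=\alpha\phi+i\beta\omega$ and $\psi_y=\alpha\phi-i\beta\omega$, with $\phi,\omega$ orthonormal, $\alpha\ge\beta\ge0$ and $\alpha^2+\beta^2=1$. Then $\|\rho_x-\rho_y\|^2=8\alpha^2\beta^2$, and \eqref{strict} gives
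\[
|T(\psi_x,\psi_y,\psi_z)|
=|\alpha^2T(\phi,\phi,\psi_z)+\beta^2T(\omega,\omega,\psi_z)|\le1-c_0\beta^2 .
\]
By duality, the symmetrization of $\psi_x\otimes\psi_y\otimes\psi_z$ has projective norm at most $\exp(-c_0\|\rho_x-\rho_y\|^2/8)$.

Choose at random $\lfloor a/3\rfloor$ disjoint ordered triples $(x,y,z)$ in $A$. By \eqref{pairs}, the sum of $\|\rho_x-\rho_y\|^2$ over these triples has mean
\[
\frac{2\lfloor a/3\rfloor}{a-1}\|Q\rho\|^2\ge\tfrac12\|Q\rho\|^2.
\]
Fix a choice attaining at least the mean. We may symmetrize each triple before applying $\cP_A$, and $\cP_A$ does not increase the projective norm. So $c_1=c_0/16$ works.
\end{proof}

\subsection{Large depth}

\begin{proposition}\label{large}
There is an absolute constant $k_0$ such that $\lambda_\mu\ge\gamma$ whenever $\mu$ has depth $k\ge k_0$ and all blocks have at least three points.
\end{proposition}

\begin{proof}
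By Schur--Weyl duality, the highest weight vectors of weight $\mu$ in $(\CC^n)^{\otimes n}$ form a copy of $S^\mu$. Let $f$ be an eigenvector for $\lambda_\mu$ in this copy. Choose a product of unit vectors $\Psi=\bigotimes_x\psi_x$ that maximizes $|\langle f,\Psi\rangle|$, and scale $f$ so that $\langle f,\Psi\rangle=1$. Put $\ell=\langle\cdot,\Psi\rangle$ and $\rho_x=\psi_x\psi_x^*$.

We begin with the usual moment map computation. For a lower triangular matrix $N$ and real $t$, the highest weight property and the maximality of $\Psi$ give
\[
\exp\Bigl(t\operatorname{Re}\sum_i\mu_iN_{ii}\Bigr)
=\Bigl|\Bigl\langle f,\bigotimes_xe^{tN}\psi_x\Bigr\rangle\Bigr|
\le\prod_x\|e^{tN}\psi_x\| .
\]
Equality holds at $t=0$, so the derivatives agree there. As $N$ is arbitrary, $\sum_x\rho_x=\diag(\mu)$. It follows that
\[
D:=\|\Pi\rho\|^2=n-\frac1n\sum_i\mu_i^2\in[k,2k].
\]
We check the hypothesis of Proposition \ref{criterion} for $p=\Pi\rho/\sqrt D$.

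Fix a block and put $\tau=\eta+\delta$. Lemma \ref{symmetrization} gives $|\ell(\cP_Af)|\le e^{-c_1k(1-\eta)}$. If $\eta\ge1/2$ and $c_1k\ge4$, this is at most $\eta^2$. If $\eta<1/2$ and $\tau\ge32e^{-c_1k/2}$, it is at most $\tau/32$. In view of \eqref{Blower}, we are left with the case
\begin{equation}\label{tiny}
\tau<32e^{-c_1k/2}.
\end{equation}

Let $W=e_1^\perp$. For $u_1,\dots,u_k\in W^n$, let $T(u_1,\dots,u_k)$ be the coefficient of $t_1\cdots t_k$ in
\[
\Bigl\langle\bigotimes_x\Bigl(e_1+\sum_it_iu_i(x)\Bigr),f\Bigr\rangle .
\]
If $u_i$ is constant, this expression does not depend on $t_i$, because $f$ is fixed by the upper unitriangular group. So $T$ is harmonic. Cauchy's estimate on $|t_i|=1/k$ gives $\|T\|\le2k^k$.

Changing phases, write $\psi_x=\alpha_xe_1+\zeta_x$ with $\alpha_x\ge0$ and $\zeta_x\in W$. Then $\sum_x\|\zeta_x\|^2=k$, so the set $U=\{x:\alpha_x^2<1/2\}$ has at most $2k$ points. Put $\xi_x=\zeta_x/\alpha_x$ off $U$ and $\xi_x=0$ on $U$. Since $f$ has exactly $k$ tensor factors in $W$, for every permutation $g$ we have
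\begin{equation}\label{expand}
\langle g\Psi,f\rangle=\sum_{\substack{S\subseteq U\\|S|\le k}}
\frac{\prod_{x\notin S}\alpha_x}{(k-|S|)!}\,
T\Bigl(\bigl(g(\zeta_x\one_{\{x\}})\bigr)_{x\in S},\,g\xi,\dots,g\xi\Bigr).
\end{equation}

We now use $\|P\Pi\rho\|^2\le2k\eta$. For $x\notin A$, the $(1,1)$ entry gives $\alpha_x^2\ge1-k/n-\sqrt{2k\eta}$. This is at least $1/2$ for large $k$, by \eqref{tiny} and $1/n\le\sqrt\delta$. Hence $U\subseteq A$. The rest of the first column gives $\|P(\alpha\zeta)\|^2\le2k\eta$, and so $\sum_{x\notin A}\|\zeta_x\|^2\le4k\eta$. Moreover $\|\xi_x-\alpha_x\zeta_x\|\le\|\zeta_x\|^2$ for all $x$. Since $\Pi Pe_x=\pi$ for $x\in A$, we obtain
\[
\|\Pi P\xi\|\le\sqrt{2k\eta}+k\sqrt\delta+4k\eta,\qquad\|\xi\|^2\le2k.
\]
Thus each function $u$ to which $g$ is applied in \eqref{expand} satisfies $\|\Pi Pu\|+k\sqrt\delta\|Qu\|\le Ck^2\sqrt\tau$. There are at most $4^k$ terms, so Lemma \ref{averaging} gives
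\[
|\ell(\cP_Af)|\le(Ck^3\sqrt\tau)^k.
\]
By \eqref{tiny}, this is at most $\tau/32$ once $k$ exceeds an absolute constant.
\end{proof}

\section{The permutation module $M^{n-2,1,1}$}

\subsection{Symmetric and antisymmetric matrices}

In this section all vectors and matrices are real. We view $M^{n-2,1,1}$ as the space of matrices with zero diagonal, on which $S_n$ acts by conjugation. Among those with zero row and column sums, the symmetric ones form $S^{n-2,2}$ and the antisymmetric ones form $S^{n-2,1,1}$; compare \cite{ST}.

The range of $Q_A$ is a nontrivial irreducible representation of $S_A$, and $S_A$ acts trivially on the range of $P_A$. By Schur's lemma, every matrix $F$ in one of these two spaces satisfies
\begin{equation}\label{PF}
\cP_AF=P_AFP_A-m_AQ_A,\qquad
m_A=-\frac{\tr(Q_AF)}{a-1}=\frac a{a-1}F[\pi_A].
\end{equation}

\begin{proposition}\label{hook}
We have $\lambda_{(n-2,1,1)}\ge\gamma$.
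\end{proposition}

\begin{proof}
If $F$ is antisymmetric, then $m_A=0$ and
\[
\langle F,F-\cP_AF\rangle_\HS=\|F\|_\HS^2-\|PFP\|_\HS^2\ge\|QF\|_\HS^2.
\]
Apply \eqref{poincare} to the columns of $F$.
\end{proof}

\begin{theorem}\label{two}
If $r$ is a sufficiently large absolute constant and all blocks have at least $r$ points, then $\lambda_{(n-2,2)}\ge\gamma$.
\end{theorem}

The proof takes the rest of the section. Suppose that $F\in S^{n-2,2}$ is nonzero and $\Delta F=\lambda F$ with $\lambda<\gamma$. Multiplying $F$ by a scalar, we assume that $\|F\|=1$ and that $1$ is an eigenvalue of the matrix $F$. Put
\[
\cM(p)=\sum_Aw_A\|Q_Ap\|^2-\lambda\|\Pi p\|^2,\qquad
\Omega_z=\sum_{A\ni z}w_A-\lambda .
\]
By \eqref{poincare}, $\cM(p)>0$ for nonconstant $p$. Taking $p=e_z$ shows that $\Omega_z>0$.

We shall construct a unit vector $u\in V$ with $\cM(u)\le0$. If all the $m_A$ were nonnegative, a top eigenvector of $F$ would do, by \eqref{PF}. To compensate for negative $m_A$, we estimate a sum of the form $\sum_z\Omega_zu_z^2Y_{zz}$ in two ways: from above by the eigenvalue equation at each point, and from below by \eqref{poincare}.

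Fix a small absolute constant $\theta>0$ and put $\eps=\theta^7$. The constants $C,c$, and those implicit in $O(\cdot)$, do not depend on $\theta$. We choose $r$ after $\theta$. The symbol $o(1)$ denotes a quantity that tends to zero as $r\to\infty$ for fixed $\theta$, uniformly in all other data. Define
\[
\chi(t)=\frac{t^2}{1-\theta t},\qquad R=(1-\theta F)^{-1},\qquad
H=FR,\qquad X=\chi(F),\qquad\alpha_z=\sqrt{X_{zz}} .
\]
Then $H=F+\theta X$, so $H_{zz}=\theta X_{zz}$. Both $H$ and $X$ annihilate the constants. We call a point $z$ \emph{regular} if $\alpha_z\le\eps$, and \emph{exceptional} otherwise. For a block $A$ put
\[
q_A=\|Q_A(F+m_A)\|_\HS^2,\qquad\nu_A=\frac{m_A}{1+\theta m_A},\qquad X_A=(F+m_A)^2R .
\]
By \eqref{PF}, $F-\cP_AF=Q(F+m)+P(F+m)Q$, and therefore
\begin{equation}\label{basic}
\|F-\cP_AF\|_\HS^2\le2q,\qquad|m|\le2\delta,\qquad m=F[\pi]+o(1)\delta .
\end{equation}

\begin{lemma}\label{alpha}
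For every block, $\|Q\alpha\|^2\le Cq$, and the sum of $\alpha_z^2$ over the exceptional points of $A$ is at most $Cq$. In particular, $A$ has at most $Cq/\eps^2$ exceptional points.
\end{lemma}

\begin{proof}
For symmetric matrices $S,T$ and a Lipschitz function $\phi$, one has $\|\phi(S)-\phi(T)\|_\HS\le\operatorname{Lip}(\phi)\|S-T\|_\HS$. This is seen by taking matrix entries between eigenbases of $S$ and $T$. Apply it with $\phi=\sqrt\chi$ to $F$ and $\bar F=\cP_AF$. The number $\alpha_*=\|\phi(\bar F)e_z\|$ is the same for all $z\in A$, and we get $\sum_{z\in A}(\alpha_z-\alpha_*)^2\le Cq$. By \eqref{PF}, $\alpha_*\le C\|\bar Fe_z\|\le C\sqrt\delta\le\eps/2$. Both assertions follow.
\end{proof}

The next lemma approximates all the numbers $\nu_A$ by a single function on $I(n)$.

\begin{lemma}\label{helly}
There are numbers $d_z$ with $|d_z|\le3/r$ such that every block satisfies
\[
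\sum_{z\in A}(d_z-\nu_A)^2\le Cq_A/r .
\]
\end{lemma}

\begin{proof}
For $z\in A$ put
\[
m_{A,z}=\frac1{a-1}\sum_{x\in A\setminus\{z\}}F_{xz},\qquad
E_{A,z}=\frac1{a-1}\sum_{x\in A\setminus\{z\}}\ \sum_{y\ne x,z}(F_{xy}-F_{zy})^2 .
\]
Replacing $F$ by $\cP_AF$ turns these quantities into $m_A$ and $0$. Hence \eqref{basic} gives
\[
\sum_{z\in A}(m_{A,z}-m_A)^2\le\frac{2q_A}{a-1},\qquad\sum_{z\in A}E_{A,z}\le8q_A .
\]
Let $A,A'$ be blocks containing $z$. Choose $x\in A\setminus\{z\}$ and $y\in A'\setminus\{z\}$ uniformly and independently. The difference $F_{xz}-F_{yz}$ is zero if $x=y$, and otherwise it equals $(F_{xy}-F_{zy})+(F_{zx}-F_{yx})$. By the Cauchy--Schwarz inequality,
\[
|m_{A,z}-m_{A',z}|\le\sqrt{E_{A,z}/(r-1)}+\sqrt{E_{A',z}/(r-1)} .
\]
For fixed $z$, the intervals with centres $m_{A,z}$ and radii $\sqrt{E_{A,z}/(r-1)}$ therefore meet pairwise, so they have a common point $t_z$. Then $\sum_{z\in A}(t_z-m_A)^2\le Cq_A/r$. Since $|m_A|\le2/r$, we may truncate $t_z$ to $[-2/r,2/r]$. Finally put $d_z=t_z/(1+\theta t_z)$.
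\end{proof}

\subsection{An inequality at each point}

For $z\in A$ and a real number $d$, write $h=He_z$ and define
\begin{align*}
b_z(d)&=(1-2\theta d)X_{zz}-(1-1/n)d^2,\\
\sigma_{A,z}(d)&=X[\pi_A]-2m_A(Q_Ah)_z-\theta m_A\|Q_Ah\|^2-2d\bar h_A-d^2\delta_A .
\end{align*}
We abbreviate $b_z^0=b_z(d_z)$ and $\sigma_{A,z}^0=\sigma_{A,z}(d_z)$.

\begin{lemma}\label{point}
There is an absolute constant $C_1$ such that, with $\tau_A=X[\pi_A]+C_1\theta^2\delta_A$,
\begin{align}
(1+\theta^2)\Omega_zX_{zz}&\le\sum_{A\ni z}w_A\tau_A&&\text{for every }z,\label{pointa}\\
\Omega_zb_z^0&\le\sum_{A\ni z}w_A\min(\sigma^0_{A,z},\tau_A)&&\text{for regular }z.\label{pointb}
\end{align}
\end{lemma}

\begin{proof}
Completing the square gives, for all vectors $y,y'$,
\[
2\langle y',Fy\rangle+\theta F[y']=X[y]+\|y'\|^2-(1-\theta F)[y'-Hy].
\]
Consider the linear functional $\Lambda(T)=2\langle h,Te_z\rangle+\theta T[h]$. We have $\Lambda(F)=X_{zz}+\|h\|^2$, and by \eqref{PF}
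\begin{multline*}
\Lambda(\cP_AF)=X[Pe_z]+\|Ph\|^2-(1-\theta F)[Ph-HPe_z]\\
-2m(Qh)_z-\theta m\|Qh\|^2 .
\end{multline*}
If $z\notin A$, then $Ph-HPe_z=-Qh$ and $(Qh)_z=0$, so this is at most $X_{zz}+\|Ph\|^2$. If $z\in A$, it is at most $\|Ph\|^2+\sigma_{A,z}(0)-\frac12\zeta_A^2$, where $\zeta_A=\|P_Ah-H\pi_A\|$. Applying $\Lambda$ to $\Delta F=\lambda F$, we obtain
\[
\Omega_zX_{zz}+\cM(h)\le\sum_{A\ni z}w_A\bigl(\sigma_{A,z}(0)-\tfrac12\zeta_A^2\bigr).
\]
On the other hand,
\[
0\le\cM(h+de_z)=\cM(h)+\Omega_z\bigl(2dh_z+(1-\tfrac1n)d^2\bigr)
-\sum_{A\ni z}w_A(2d\bar h_A+d^2\delta_A).
\]
Since $h_z=\theta X_{zz}$, it follows that for every real $d$
\begin{equation}\label{pointd}
\Omega_zb_z(d)\le\sum_{A\ni z}w_A\bigl(\sigma_{A,z}(d)-\tfrac12\zeta_A^2\bigr).
\end{equation}

Put $\kappa=2h_z+\theta\|h\|^2$. This number does not depend on $A$, and $0\le\kappa\le C\theta X_{zz}$. We can write
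\[
\sigma_{A,z}(d)=X[\pi]-m\kappa+2m\bar h_A+\theta m\|Ph\|^2-2d\bar h_A-d^2\delta .
\]
Here $|m\bar h_A|\le C\delta^{3/2}$ and $\theta|m|\|Ph\|^2\le\zeta_A^2/4+C\delta^2$. Moreover $|\bar h_A-H[\pi]|\le\zeta_A\sqrt\delta$ and $|H[\pi]-m|\le C\theta\delta$. Using $2|d|\zeta_A\sqrt\delta\le\zeta_A^2/4+4d^2\delta$, we get
\begin{equation}\label{sigmaupper}
\sigma_{A,z}(d)-\tfrac12\zeta_A^2
\le X[\pi]-m(\kappa+2d)+C\delta\bigl(\theta|d|+d^2+r^{-1/2}\bigr).
\end{equation}

For $d=-\kappa/2$, the right side is at most $X[\pi]+C\theta^2\delta$, and $b_z(d)\ge(1-C\theta^2)X_{zz}$. Since $0\le X[\pi]\le C\delta$, inequality \eqref{pointd} gives \eqref{pointa}. For regular $z$ and $d=d_z$, we have $|\kappa+2d|\le\theta^2$, so the right side of \eqref{sigmaupper} is again at most $X[\pi]+C\theta^2\delta$. The left side is also at most $\sigma^0_{A,z}$, and \eqref{pointb} follows.
\end{proof}

The rates $w_A$ may be arbitrarily large. For this reason the errors in the next lemma have to be proportional to $q_A$.

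\begin{lemma}\label{block}
For every block $A$,
\begin{equation}\label{blocka}
\sum_{z\in A}(b_z^0-\sigma^0_{A,z})=\tr(QX_A)+o(1)q ,
\end{equation}
and there is a number $\sigma_*=O(\delta)$ such that
\begin{equation}\label{blockb}
\sum_{z\in A}(\sigma^0_{A,z}-\sigma_*)^2\le o(1)\delta q .
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
\Xi=Q(H+\nu)=\frac{Q(F+m)R}{1+\theta m},
\]
so that $\|\Xi\|\le C$ and $\|\Xi\|_\HS^2\le Cq$. For $z\in A$ and $h=He_z$ we have
\begin{align*}
(Qh)_z&=\Xi_{zz}-\nu(1-1/a),\\
\|Qh\|^2&=\|\Xi e_z\|^2-2\nu\Xi_{zz}+\nu^2(1-1/a),\\
\bar h_A&=H[\pi]+(\Xi\pi)_z .
\end{align*}
Substitute these in $\sigma^0_{A,z}$, and let $\sigma_*$ be the value obtained on replacing $\Xi$ by $0$ and $d_z$ by $\nu$. Then $\sigma_*=O(\delta)$ and
\[
|\sigma^0_{A,z}-\sigma_*|\le C\delta\bigl(\|\Xi e_z\|+|d_z-\nu|\bigr)+Cr^{-1}|(\Xi\pi)_z| .
\]
Squaring, summing and using Lemma \ref{helly} gives \eqref{blockb}.

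For \eqref{blocka}, note that $\tr Q(F+m)=0$ and $(1+\theta m)R=1+\theta(F+m)R$. Together with $\theta X=H-F$, these give
\[
\tr\Xi=\frac{\theta\tr(QX_A)}{(1+\theta m)^2}=O(q),\qquad
\tr(QX)=\frac{\tr(QX_A)}{(1+\theta m)^2}+(a-1)m\nu .
\]
From the definitions,
\[
b_z^0-\sigma^0_{A,z}=X_{zz}-X[\pi]+2(m-d_z)(Qh)_z+\theta m\|Qh\|^2-(1-1/a)d_z^2 .
\]
Summing over $z\in A$, we obtain
\begin{multline*}
\tr(QX)+(a-1)(-2m\nu+\theta m\nu^2+\nu^2)+2(m-\nu-\theta m\nu)\tr\Xi\\
+\sum_{z\in A}\Bigl(\theta m\|\Xi e_z\|^2-2(d_z-\nu)\Xi_{zz}-(1-1/a)(d_z-\nu)^2\Bigr).
\end{multline*}
The last sum is $O(q/\sqrt r)$ by Lemma \ref{helly}. Since $m=\nu(1+\theta m)$, the coefficient of $\tr\Xi$ is zero and the second term is $-(a-1)m\nu$. This cancels the corresponding term in $\tr(QX)$, and \eqref{blocka} follows.
\end{proof}

\subsection{A diagonal perturbation}

Define the cutoff function
\[
\omega(t)=(1+\theta)\min\bigl(1,\max(0,3t-2)\bigr).
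\]
Since $\chi$ is convex, $\chi'(1)\le3\chi(1)$ and $1+\theta=(1-\theta^2)\chi(1)$, we have $\omega\le(1-\theta^2)\chi$ on $[-2,2]$. For $\varphi\in[-\eps,\eps]^n$ put
\[
\Phi=F+\Pi\diag(\varphi)\Pi,\qquad Y=\omega(\Phi),\qquad\beta_z=\sqrt{Y_{zz}} .
\]
The matrix $Y$ is positive semidefinite and annihilates the constants. Below, products of vectors are taken coordinatewise.

\begin{lemma}\label{compare}
If $y\in V$ and $|m|,|t_0|\le\eps$, then
\[
Y[y]\le(1-\theta^2/2)\,R[(F+m)y]+C\theta^{-2}\|(\varphi-t_0)y\|^2 .
\]
\end{lemma}

\begin{proof}
As $\omega$ vanishes below $2/3$, on $[-2,2]$ we have
\[
\omega(t)\le(1-\theta^2)(1+C\eps)\frac{(t+m-t_0)^2}{1-\theta t}.
\]
Also $(1-\theta\Phi)^{-1}\le(1+C\eps)R$ and $(\Phi+m-t_0)y=(F+m)y+\Pi((\varphi-t_0)y)$. It remains to use $R[y_1+y_2]\le(1+\theta^2/4)R[y_1]+5\theta^{-2}R[y_2]$.
\end{proof}

\begin{lemma}\label{fixed}
There is $\varphi\in[-\eps,\eps]^n$ such that
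\[
\varphi_z=\begin{cases}(b_z^0-Y_{zz})/\theta&\text{if $z$ is regular},\\
\theta\eps\alpha_z&\text{if $z$ is exceptional}.\end{cases}
\]
At regular points, $\beta_z\le C\eps$ and $|\varphi_z|\le C\eps^2/\theta$.
\end{lemma}

\begin{proof}
For every $\varphi$ in the cube and every regular $z$, we have $\beta_z\le C\|\Phi e_z\|\le C\eps$ and $|b_z^0|\le C\eps^2$. So the right side defines a continuous map of the cube into itself. Apply Brouwer's fixed point theorem.
\end{proof}

From now on $\varphi$ is this fixed point. Put
\[
b_z=Y_{zz}+\theta\varphi_z,\qquad
\sigma_{A,z}=\begin{cases}\min(\sigma^0_{A,z},\tau_A)&\text{if $z$ is regular},\\
\tau_A&\text{if $z$ is exceptional}.\end{cases}
\]
At a regular point, $b_z=b_z^0$. At an exceptional point, Lemma \ref{compare} with $y=\Pi e_z$ and $m=t_0=0$ gives
\[
Y_{zz}\le(1-\theta^2/2)X_{zz}+C\theta^{-2}(\varphi_z^2+\eps^2/n)\le X_{zz},
\]
and so $b_z\le(1+\theta^2)X_{zz}$. Therefore Lemma \ref{point} yields
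\begin{equation}\label{sub}
\Omega_zb_z\le\sum_{A\ni z}w_A\sigma_{A,z}\qquad\text{for every }z .
\end{equation}

\begin{lemma}\label{gain}
For every block $A$ we have
\begin{enumerate}
\item $\tr(QY)\le Cq$;
\item $\|Q\sigma_{A,\cdot}\|^2\le o(1)\delta q$;
\item $\Gamma_A:=\sum_{z\in A}(b_z-\sigma_{A,z})-\tr(QY)\ge c\,\theta^2\eps\,q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ and $z$ are regular, Lemma \ref{fixed} and the definition of $b^0$ give
\[
|\varphi_x-\varphi_z|\le C\theta^{-1}\eps\bigl(|\alpha_x-\alpha_z|+|\beta_x-\beta_z|+|d_x-d_z|\bigr).
\]
If one of them is exceptional, then $|\varphi_x-\varphi_z|\le C\theta^{-1}\eps\max(\alpha_x,\alpha_z)$. Also $\|Q\beta\|^2\le\tr(QY)$, by \eqref{pairs} applied to the vectors $Y^{1/2}e_z$. Hence \eqref{pairs} and Lemmas \ref{alpha} and \ref{helly} give
\[
\|Q\varphi\|^2\le C\theta^{-2}\eps^2\bigl(q+\tr(QY)\bigr).
\]
Lemma \ref{compare} with $m=m_A$ and $t_0=\bar\varphi_A$ gives, for every $A'\subseteq A$,
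\begin{equation}\label{subset}
\sum_{z\in A'}Y[Qe_z]\le(1-\theta^2/2)\sum_{z\in A'}X_A[Qe_z]+C\theta^{-2}\|Q\varphi\|^2 .
\end{equation}
For $A'=A$, this shows that $\tr(QY)\le Cq+C\theta^{-2}\|Q\varphi\|^2$. Since $\theta^{-4}\eps^2$ is small, we obtain the first assertion, and with it
\begin{equation}\label{Qphi}
\|Q\varphi\|^2\le C\theta^{-2}\eps^2q .
\end{equation}

For the second assertion, compare $\sigma_{A,z}$ with the constant $\min(\sigma_*,\tau_A)$. The regular points are covered by \eqref{blockb}. Each exceptional point contributes at most $C\delta^2$, and there are at most $Cq/\eps^2$ of them.

For the third assertion, let $z\in A$ be exceptional. As $\Pi e_z=Qe_z+\pi$ and $\|\pi\|=o(1)$, we have
\[
b_z^0-\sigma^0_{A,z}=X_A[Qe_z]+o(1),\qquad
b_z-\sigma_{A,z}=Y[Qe_z]+\theta^2\eps\alpha_z+o(1),
\]
and $X_A[Qe_z]=\alpha_z^2+o(1)\le C\alpha_z$. By Lemma \ref{alpha}, these errors add up to $o(1)q$. At a regular point, $b_z-\sigma_{A,z}\ge b_z^0-\sigma^0_{A,z}$. Let $A'$ be the set of regular points of $A$. Then \eqref{blocka} gives
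\[
\Gamma_A\ge\sum_{z\in A'}(X_A-Y)[Qe_z]+c\,\theta^2\eps\sum_{z\in A\setminus A'}X_A[Qe_z]-o(1)q .
\]
By \eqref{subset} and \eqref{Qphi}, this is at least $c\,\theta^2\eps\tr(QX_A)-C\theta^{-4}\eps^2q-o(1)q$. Finally, $\tr(QX_A)\ge q/2$ and $\theta^{-4}\eps^2=\theta^3\eps$.
\end{proof}

\subsection{The top eigenvector}

\begin{proof}[Proof of Theorem \ref{two}]
Let $s$ be the largest eigenvalue of $\Phi$, and let $u$ be a corresponding unit eigenvector. Then $|s-1|\le\eps$ and $u\in V$. For each block put
\[
v_A=Q_Au,\qquad Z_A=(s-\Phi)[v_A]=(s-\Phi)[P_Au]\ge0 .
\]
Then $\Phi[u]-\Phi[P_Au]=s\|v_A\|^2+Z_A$. Multiply by $w_A$, sum, and subtract $\lambda\Phi[u]$. By \eqref{PF} and the eigenvalue equation, $F$ contributes $-\sum_Aw_Am_A\|v_A\|^2$ to the result. Hence
\begin{multline}\label{identity}
s\cM(u)+\sum_Aw_AZ_A=-\sum_Aw_Am_A\|v_A\|^2\\
+\sum_z\Omega_z\varphi_zu_z^2-\sum_Aw_A\bar u_A^2\sum_{z\in A}\varphi_z .
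\end{multline}

Next use $\cM(p)\ge0$ for the function $p_z=u_zY^{1/2}e_z$. Since $Y[u]=\omega(s)$ and $\lambda\le\sum_Aw_A\|v_A\|^2$, we get
\begin{equation}\label{schur}
\sum_z\Omega_zY_{zz}u_z^2\ge\sum_Aw_A\Bigl(\frac1aY[u\one_A]-\frac{\omega(s)}n\|v_A\|^2\Bigr).
\end{equation}
Recall that $\theta\varphi_z=b_z-Y_{zz}$. Combining \eqref{identity}, \eqref{sub} and \eqref{schur} gives $\theta s\cM(u)\le\sum_Aw_AT_A$, where
\begin{multline*}
T_A=-\theta Z-\theta m\|v\|^2+\sum_{z\in A}u_z^2\sigma_{A,z}\\
-\frac1aY[u\one_A]+\frac{\omega(s)}n\|v\|^2-\bar u^2\sum_{z\in A}(b_z-Y_{zz}).
\end{multline*}
We show that $T_A\le0$ for every block.

For $t\le s$ we have $0\le\omega(s)-\omega(t)\le4(s-t)$. Therefore
\[
Y[v]\ge\omega(s)\|v\|^2-4Z,\qquad\|(\omega(s)-Y)v\|^2\le CZ .
\]
Substituting $u\one_A=v+\bar u\one_A$, and using $\sigma_{A,z}\le\tau_A$, we find
\begin{multline}\label{TA}
T_A\le-(\theta-4/a)Z+\bigl(\tau_A-\theta m-\omega(s)\delta\bigr)\|v\|^2-\Gamma_A\bar u^2\\
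+2\bar u\langle v,\sigma_{A,\cdot}\rangle-2\bar u\langle v,Y\pi\rangle .
\end{multline}

The convex function $\chi(t)-\theta t$ attains its maximum on $[-1,1]$ at $t=1$, because $\chi(1)-\chi(-1)\ge2\theta$. Thus $X[\pi]-\theta F[\pi]\le(\chi(1)-\theta)\delta$. Since $\omega(s)\ge\chi(1)-C\theta^2$, it follows from \eqref{basic} that
\[
\tau_A-\theta m-\omega(s)\delta\le(-\theta+C\theta^2)\delta\le-\theta\delta/2 .
\]

By Lemma \ref{gain}, $|\langle v,\sigma_{A,\cdot}\rangle|\le o(1)\sqrt{\delta q}\,\|v\|$. We claim that also
\[
|\langle v,Y\pi\rangle|\le C\sqrt{\delta qZ}.
\]
If $\|v\|^2\le2Z$, this follows from $\langle v,Y\pi\rangle^2\le Y[v]\,Y[\pi]\le C\delta\|v\|^2\tr(QY)$ and Lemma \ref{gain}. If $\|v\|^2>2Z$, then $(F+m)[v]\ge\|v\|^2/3$, so that $q\ge1/9$. In this case the claim follows from
\[
|\langle v,Y\pi\rangle|=|\langle(Y-\omega(s))v,\pi\rangle|\le C\sqrt{\delta Z}.
\]

Inserting these estimates and the bound on $\Gamma_A$ in \eqref{TA}, we arrive at
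\[
T_A\le-\frac\theta2\bigl(Z+\delta\|v\|^2\bigr)-c\,\theta^2\eps\,\bar u^2q
+o(1)\,|\bar u|\sqrt q\,\bigl(\sqrt Z+\sqrt\delta\|v\|\bigr).
\]
For large $r$ the right side is nonpositive. Hence $\cM(u)\le0$, which contradicts $\cM(u)\ge\gamma-\lambda>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k_0$ from Proposition \ref{large}. Choose $r\ge3$ large enough for Theorem \ref{two}, and for Proposition \ref{bounded} with $3\le k<k_0$. Together with Proposition \ref{hook}, these results cover all partitions of depth at least two.
\end{proof}

\section{Applications}

\subsection{Pooling of urns}

Consider $h\ge2$ urns containing $a_1,\dots,a_h$ numbered balls, with $n$ balls in all. For $J\subseteq I(h)$ put $a_J=\sum_{j\in J}a_j$. At rate $w_J$, the urns in $J$ are pooled and refilled uniformly. The generator is an invariant operator on $M^{a_1,\dots,a_h}$, and in general it is not in the centre of the commutant.

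\begin{corollary}
Suppose that $a_J\ge r$ whenever $w_J>0$. Then the spectral gap of the urn model equals that of the chain on $I(h)$ that jumps from $i$ to $j$ at rate $a_j\sum_{J\ni i,j}w_J/a_J$.
\end{corollary}

\begin{proof}
The urn model is a quotient of a block shuffle, and the chain on $I(h)$, which follows one ball, is a quotient of the urn model. By Theorem \ref{main}, it suffices to show that $\gamma$ is attained at a vector that is constant on each urn. On the vectors of $V$ supported in urn $i$, the operator $\Delta$ is the scalar $\sum_{J\ni i}w_J$. The centred indicator of that urn has Rayleigh quotient
\[
\sum_{J\ni i}w_J\frac{1-a_i/a_J}{1-a_i/n},
\]
which is no larger.
\end{proof}

\subsection{Conditional variances and wreath products}

Let $g$ be a uniform random permutation. Conditioning on the restriction $g|_S$ amounts to averaging over the permutations of the complement of $S$. So Theorem \ref{main} can be restated as follows.

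\begin{corollary}
Let $c_S\ge0$ be given for the sets $S\subseteq I(n)$ with $|S|\le n-r$. Let $\kappa$ be the largest eigenvalue of $\sum_Sc_SP_{I(n)\setminus S}$ on $V$. Then every function $f$ on $S_n$ satisfies
\[
\sum_Sc_S\Var\Bigl(\mathbb E\bigl[f(g)\bigm|g|_S\bigr]\Bigr)\le\kappa\Var f(g).
\]
Equality holds for some nonconstant function of $g^{-1}(1)$ alone.
\end{corollary}

Now let $G$ be a finite group, and replace $\cP_A$ by the average over the subgroup $G\wr S_A$ of $G\wr S_n$. Levhari and Puder \cite{LP} proved that, for any rates, the resulting walk has the same spectral gap as the block shuffle on $S_n$. Their theorem and ours give:

\begin{corollary}
If all blocks have at least $r$ points, the walk on $G\wr S_n$ has spectral gap $\gamma$, for every finite group $G$.
\end{corollary}

\subsection{Concluding remarks}

\begin{itemize}
\item It is essential that each move shuffles a single block. Arrange $n=l^2$ points in a square, with $l\ge2$. Let $\cP'$ shuffle all the rows at once, and $\cP''$ all the columns. On $V$ these projections are mutually orthogonal, so the least eigenvalue of $2-\cP'-\cP''$ is $1$. In $S^{n-2,2}$, the centred indicators of ``same row'' and ``same column'' are fixed by $\cP'$ and $\cP''$ respectively, and they are not orthogonal. Hence the least eigenvalue there is smaller than $1$, however large $l$ is.

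\item Caputo's conjecture remains open when blocks with fewer than $r$ points are present, apart from the cases in \cite{AKP,BC,CLR}. If there are no blocks of size two, Proposition \ref{large} confines a possible counterexample to bounded depth.

\item For $r=2$, some argument that loses nothing is needed. On the cycle with four vertices and equal rates one has $\lambda_{(2,2)}=\gamma$, whereas our estimates rely on a margin.
\end{itemize}

\end{document}
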